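\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tM}{\tilde{M}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\T}{\mathcal{T}}

\begin{document}
\title{Closed 1-forms with few critical points in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the minimal number of critical points of a Morse form in a controlled 1-connected cohomology class on a closed smooth 5-manifold. If the Novikov complex is not simple homotopy equivalent to zero, this number equals the least number of generators of a complex in its simple homotopy type, just as in higher dimensions. In the remaining case it is 0 or 2, and both values occur. So the failure of the smooth Whitney trick costs at most one pair of critical points, and only in the fibering problem. No assumption is made on the fundamental group or on the rationality of the class. The proof winds a single critical point of index 2 around the manifold, which supplies the level sets with any number of summands $S^2\times S^2$.
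\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth manifold with fundamental group $G$, and let $\alpha\in H^1(M;\R)$ be a nonzero class with period homomorphism $\chi:G\to\R$. A \emph{Morse form} is a closed 1-form with nondegenerate critical points. The basic problem of the theory begun by Novikov \cite{No} is to find the least number $m(\alpha)$ of critical points of a Morse form in $\alpha$. For integral $\alpha$ this concerns Morse functions $M\to S^1$, and $m(\alpha)=0$ means that $\alpha$ comes from a fibration.

The critical points of a Morse form are a basis of its Novikov complex. This is a free complex over the Novikov ring $\Lambda=\widehat{\Z G}_\chi$, simple homotopy equivalent to $C_*(M;\Lambda)=\Lambda\otimes_{\Z G}C_*(\tM)$. Let $\mu(\alpha)$ be the least total rank of a based free complex in this simple homotopy type. Then $m(\alpha)\geq\mu(\alpha)$.

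For $\dim M\geq6$ the question of equality has a long history. Farber \cite{Fa} treated $G=\Z$, and Pajitnov \cite{P1,P2} treated free abelian groups and rational classes with finitely presented kernel. Latour \cite{La} settled the case $\mu(\alpha)=0$. Sch\"utz \cite[Th.~1.2]{Sch} then showed that $m(\alpha)=\mu(\alpha)$ for every class which is controlled 1-connected, or $CC^1$. For rational classes this condition says that $\ker\chi$ is finitely presented. By Damian \cite{Da} it cannot be dropped.

All these proofs use the Whitney trick in a level set, so they stop at dimension five. There the statement itself is false: Donaldson's theorem \cite{Do} produces classes which satisfy all of Latour's conditions and do not fiber smoothly, see Kearton \cite{Ke}, Weinberger \cite{We} and Example \ref{e8}. The positive results known to us are of two kinds. Some concern topological fibrations, under restrictions on the fundamental group \cite{We,Kh}. Others, such as the stable $s$-cobordism theorem of Lawson and Quinn \cite{Law,Qu}, change the manifold by an unspecified number of summands $S^2\times S^2$. We know of no earlier upper bound for $m(\alpha)$ in terms of $\mu(\alpha)$ in dimension five, even for $G=\Z$. Our main result is the following.

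\begin{theo}\label{main}
Let $M$ be a closed connected smooth 5-manifold and let $\alpha\in H^1(M;\R)$ be $CC^1$.
\begin{enumerate}
\item If $\mu(\alpha)>0$, then $m(\alpha)=\mu(\alpha)$.
\item If $\mu(\alpha)=0$, then $m(\alpha)$ is $0$ or $2$. Both values occur.
\end{enumerate}
\end{theo}

We deduce it from a realization theorem.

\begin{theo}\label{real}
Let $M$ and $\alpha$ be as in Theorem \ref{main}. Suppose that $C_*(M;\Lambda)$ is simple homotopy equivalent to a based complex $\Lambda^k\to\Lambda^k$ in degrees $3$ and $2$, where $k\geq1$. Then $\alpha$ contains a Morse form with $k$ critical points of index $2$, $k$ of index $3$, and no others.
\end{theo}

The first application extends Farber's theorem to dimension five. Here $b_2$ is the rank of $H_2(M;\Lambda)$, and $q_2$ is the least number of generators of its torsion submodule.

\begin{coro}\label{farber}
Let $M$ be a closed connected smooth 5-manifold with $G=\Z$, and let $\alpha\neq0$. If $b_2+q_2>0$, then $m(\alpha)=2(b_2+q_2)$. Otherwise $m(\alpha)\leq2$.
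\end{coro}

The second is a version of Stallings' fibering theorem which holds up to one pair of critical points.

\begin{coro}\label{asph}
Let $M$ be a closed aspherical smooth 5-manifold with $\Wh(G)=0$. Every epimorphism $G\to\Z$ with finitely presented kernel is induced by a Morse function $M\to S^1$ with at most two critical points.
\end{coro}

Let us describe the idea. Lowering a critical point of index 2 past a level performs a surgery on that level, and for a trivial attaching circle this adds an $S^2$-bundle over $S^2$. For a real-valued function this can be done only once. For a closed 1-form the critical point can be lowered indefinitely, and it passes the same level again each time it goes round $M$. One critical point therefore provides arbitrarily many stabilizations, while neither $M$ nor the number of critical points changes. This is why $k\geq1$ is needed in Theorem \ref{real}.

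The summands are then used as in the stable topology of 4-manifolds \cite{Nor,CS,Qu,FQ}, together with Casson's finger moves \cite{Ca}. These techniques are classical. What has to be added is control over translates: for an irrational class every modification recurs at a dense set of heights. We therefore make all Whitney moves at once, and we also use the summands to remove the trajectories joining a Whitney disc to a translate of a Whitney disc.

We do not remove the hypothesis $CC^1$, and we give no criterion to decide between the two values in Theorem \ref{main}(2). The Novikov complex cannot provide one.

Section \ref{s2} collects the elementary moves and Section \ref{s3} prepares the spare critical point. Sections \ref{s4} and \ref{s5} prove the cancellation theorem. The results above are deduced in Sections \ref{s6} and \ref{s7}.

\subsection*{Notation}
We follow the conventions of \cite{Sch}. From now on $\dim M=5$. A Morse form $\omega$ in $\alpha$ pulls back to $df$ on the universal cover $\tM$, and $f(gx)=f(x)+\chi(g)$. Critical points, levels and trajectories are taken in $\tM$ unless we say otherwise. The class $\alpha$ is $CC^1$ if for each $r>0$ there is a $\lambda$ such that, for all $s$ and $i\leq1$, every map $S^i\to f^{-1}[s-r,s+r]$ extends to a map $D^{i+1}\to f^{-1}[s-r-\lambda,s+r+\lambda]$.

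A gradient $v$ of $\omega$ has $\omega(v)>0$ away from the critical points and is standard near them. We write $W^s(x)$ for the descending and $W^u(x)$ for the ascending disc of a critical point $x$. The gradient is \emph{transverse} if these discs meet transversely. It is \emph{generic} if in addition its closed orbits in $M$ are hyperbolic, and hence countable in number. The \emph{height} of a trajectory segment is the difference of the values of $f$ at its ends.

The ring $\Lambda$ consists of the series $\sum n_gg$ which have finitely many terms with $\chi(g)\geq c$ for each $c$. The norm $\|\cdot\|$ of a series is the largest value of $e^{\chi(g)}$ on its support, and the norm of a matrix is the largest norm of an entry. Torsion is taken in $\Wh(G;\chi)$, the quotient of $K_1(\Lambda)$ by the units $\pm g$ and $1-a$ with $\|a\|<1$. The signed number of trajectories from $y$ down to $x$ is $n(y,x)$, and $[y:x]=\sum_gn(y,gx)g$.

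\section{Moving critical points and changing the gradient}\label{s2}

Call a Morse form \emph{reduced} if all its critical points have index 2 or 3. A $CC^1$ class contains a reduced form \cite[Prop.~4.4]{Sch}. Let $\omega$ be reduced and $v$ transverse. The discs $W^s(x)$ with $x$ of index 2 and $W^u(y)$ with $y$ of index 3 have dimension 2, and we call them \emph{thin}. The remaining discs have dimension 3. A generic 2-complex in $\tM$ misses all thin discs. A generic curve misses all discs, so it can be flowed into any level. In particular the regular levels are connected.

We use the usual compactness facts of Novikov theory, see \cite[\S2]{La}. The function $f$ is unbounded on every half-trajectory which does not tend to a critical point. The segments of bounded height which meet a compact set lie in a compact set, and any sequence of them has a subsequence converging to a broken segment.

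Call two compact sets \emph{$\rho$-separated} if no segment of height at most $\rho$ meets both. If they also miss the thin discs of the critical points lying between them in height, then small neighborhoods of them are $\rho$-separated too. Otherwise a broken segment would join them. A break of index 2 would put its lower end on a thin disc, and a break of index 3 its upper end.

The first move is a special case of \cite[Lm.~3.2]{Sch}.

\begin{lem}\label{move}
The value of $f$ at a critical point $x$ of index $2$ can be lowered by any amount, and at a critical point $x$ of index $3$ it can be raised by any amount. The class $\alpha$ and the critical points are unchanged, and $v$ remains a gradient. The change is supported in an arbitrarily small neighborhood of the translates of a compact part of the thin disc of $x$.
\end{lem}

By \emph{widening the gap} we mean lowering all points of index 2 by a common amount and raising all points of index 3 by a common amount.

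\begin{lem}\label{level}
Let $C\subset\tM$ be a compact set which misses all thin discs. After widening the gap there is a regular level which meets every trajectory through $C$.
\end{lem}

\begin{proof}
Suppose $|f|\leq R$ on $C$. If a trajectory through $C$ has an upper endpoint, this has index 3 and value above $-R$. If it has a lower endpoint, this has index 2 and value below $R$. Move all critical values by $R+1$ and take a regular level near $0$.
\end{proof}

The second move is the standard one of \cite[Lm.~4.7]{Mi}, done equivariantly. Let $U$ be a compact subset of a regular level which is disjoint from its other translates. Any isotopy of the level supported in $U$ is the holonomy of a gradient which differs from $v$ only in a thin collar of $U$ and its translates.

\begin{defi}
Let $p_1,\dots,p_r$ and $q_1,\dots,q_r$ be critical points of index 2 and 3, lying in distinct $G$-orbits. They are \emph{prepared with gap $\Gamma>0$} if $f(p_i)=0$ and $f(q_i)=\Gamma$ for all $i$, if $n(q_i,p_i)=1$, and if $n(y,x)=0$ for all other critical points $y,x$ with $f(y)-f(x)\leq\Gamma$, apart from the translates of the pairs $(q_i,p_i)$.
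\end{defi}

This property survives widening the gap, after adding a constant to $f$ and increasing $\Gamma$. It also survives lowering any other point of index 2.

\begin{lem}\label{indep}
Being prepared does not depend on the transverse gradient.
\end{lem}

\begin{proof}
Let $v$ and $w$ be transverse gradients of $\omega$ which agree near the critical points; this is the only case we need. The chain map $\psi=\psi_{v,w}$ of \cite[App.~A]{Sch} counts the intersections of a small perturbation of $W^s(y,v)$ with $W^u(x,w)$, for $x$ and $y$ of equal index. If $x=y$ there is one positive intersection, and if $x\neq y$ and $f(x)\geq f(y)$ there is none. So $\psi$ and $\psi^{-1}$ differ from the identity by terms which strictly lower $f$. Every term of $\partial_v$ lowers $f$ by at least $\Gamma$. Hence $\partial_w=\psi\partial_v\psi^{-1}$ differs from $\partial_v$ by terms which lower $f$ by more than $\Gamma$.
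\end{proof}

\section{Winding a critical point around the manifold}\label{s3}

We arrange that the descending disc of one critical point runs down a narrow tube which spirals towards a closed orbit.

\begin{prop}\label{tube}
Let $\alpha$ be $CC^1$, let $\omega$ be a reduced form in $\alpha$, and let $p_0$ be a critical point of index $2$. After widening the gap there are a generic gradient $v$, a closed orbit $\gamma\subset M$ and a closed 4-ball $B\subset\tM$ transverse to $v$ with the following properties. Let $\T$ be the union of the descending half-trajectories starting in $B$.
\begin{enumerate}
\item None of these half-trajectories tends to a critical point, and $\T$ projects injectively to $M$.
\item Every trajectory in $W^s(p_0)\setminus\{p_0\}$ crosses the interior of $B$.
\item For every neighborhood of $\gamma$ there is an $s$ such that $\T\cap\{f\leq s\}$ projects into it.
\end{enumerate}
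\end{prop}

\begin{proof}
Start with a transverse gradient. A small circle around $p_0$ in $W^s(p_0)$ can be flowed into any lower level. By $CC^1$ it therefore bounds a singular disc in $\{f<f(p_0)\}$, and we may assume that the interior of this disc misses the thin discs. Choose $t_1<f(p_0)$ above the disc. Raise the points of index 3 so far that all ascending trajectories from the disc reach the level $t_1$, which we may take to be regular. Then the circle $c=W^s(p_0)\cap f^{-1}(t_1)$ is null-homotopic in this level.

The 4-manifold $f^{-1}(t_1)/\ker\chi$ maps injectively to $M$. Homotopic circles in a 4-manifold are isotopic, so $c$ bounds an embedded disc $\Delta$ in it. For the rest of the proof we work in $M$. Let $E$ be the image of the compact disc $W^s(p_0)\cap\{f\geq t_1\}$. By general position $\Delta\cap E=c$.

Choose an interior point $y$ of $\Delta$ whose descending trajectory does not tend to a critical point. This trajectory accumulates at a regular point. Closing it up gives a closed curve $\gamma$ on which $\omega$ has no zero, and a descending arc $\beta$ from $y$ to $\gamma$. By general position $\beta\cup\gamma$ is embedded and meets $\Delta\cup E$ only in $y$. Let $Q$ be a thin flow box below a small 4-ball neighborhood of $\Delta$ in its level. We may assume that $Q$ meets $E$ only in $c$, misses $\gamma$, and meets $\beta$ only in an initial piece of trajectory, ending at a point $y'$ in the bottom of $Q$.

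The condition $\omega(v)>0$ is convex. So we can change $v$ near $\beta\cup\gamma$, outside $Q\cup E$, to make $\gamma$ a hyperbolic attracting orbit of $-v$ and to make the descending trajectory of $y'$ converge to $\gamma$ without returning to $Q$. The same then holds for all points of a small ball $B$ around $y'$ in the bottom of $Q$. Finally change $v$ inside $Q$ so that its holonomy carries $c$ into the interior of $B$.

A suitable lift of $B$ now satisfies (1)--(3). These properties persist under a small perturbation of $v$, with $\gamma$ moving slightly, so $v$ can be made generic.
\end{proof}

By (1) no trajectory meets two different translates of $\T$. If $f>t$ on $gB$, then $g\T\cap f^{-1}(t)$ is a 4-ball, which we call a \emph{cross-section}. It contains the circle $W^s(gp_0)\cap f^{-1}(t)$ and meets the descending disc of no other translate of $p_0$. By (2) and (3) the union of $\gamma$ and the image of $W^s(p_0)$ is compact. We write $\Theta\subset\tM$ for its preimage. All of this remains true after applying Lemma \ref{move}, which does not change $v$.

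\section{Immersed Whitney discs}\label{s4}

In this section $\alpha$ is $CC^1$, the form $\omega$ is reduced, and $p_1,\dots,p_r,q_1,\dots,q_r$ are prepared with gap $\Gamma$. We assume that $v$ is as in Proposition \ref{tube}, for a point $p_0$ which is not a translate of $p_1,\dots,p_r$.

Call a trajectory from $gq_i$ to $hp_j$ \emph{short} if $\chi(h)\geq\chi(g)$, that is, if its height is at most $\Gamma$. Finitely many short trajectories start at $q_i$. Choose one of them, $\sigma_i$, ending at $p_i$, so that the others fall into pairs with equal endpoints and opposite signs. Fix such pairs. Let $d\geq0$ be the largest $\chi(h)$ for which a short trajectory joins some $q_i$ to some $hp_j$. Put
\[
Z^-=\bigcup_{i,\ \chi(g)\leq d}\overline{W^s(gq_i)},\qquad
Z^+=\bigcup_{j,\ \chi(h)\geq0}\overline{W^u(hp_j)},\qquad
X=\tM\setminus(Z^-\cup Z^+).
\]
Both unions are locally finite and invariant under the flow, and taking closures adds only thin discs. Call the 3-dimensional discs occurring here \emph{essential}.

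\begin{lem}\label{compl}
\begin{enumerate}
\item The group $\pi_1X$ is normally generated by the commutators $[a,b]$, where $a$ is a meridian of an essential descending disc and $b$ is a meridian of an essential ascending disc, with arbitrary paths to the base point.
\item A meridian of $W^s(q_i)$ bounds a connected oriented singular surface $S_i$ in $X$ whose union with the meridian disc is null-homologous in $\tM$.
\end{enumerate}
\end{lem}

\begin{proof}
A generic loop in $\tM\setminus Z^+$ flows down into an arbitrarily low level without meeting $Z^+$. By $CC^1$ it is then null-homotopic in $\{f<0\}$, which is disjoint from $Z^+$. So $\tM\setminus Z^+$ is simply connected, and likewise $\tM\setminus Z^-$. Hence $P=\pi_1X$ is normally generated by the meridians $a$, and also by the meridians $b$. If $P$ is perfect, then $P=[\langle\!\langle a\rangle\!\rangle,\langle\!\langle b\rangle\!\rangle]$, which is (1).

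Let $a_{g,i},b_{h,j}\in H_1(X)$ be the meridians of the essential discs $W^s(gq_i)$ and $W^u(hp_j)$. They generate $H_1(X)$. Take a small 2-sphere around $gq_i$ in $W^s(gq_i)$ and push it slightly off this disc. It misses $Z^-$, and it meets $Z^+$ transversely, once for each trajectory from $gq_i$ to a point $hp_j$ with $\chi(h)\geq0$. Therefore
\[
\sum_{j,\ \chi(h)\geq0}\pm\, n(gq_i,hp_j)\,b_{h,j}=0 .
\]
Let $\chi(g)\geq0$. Since the points are prepared, this expresses $b_{g,i}$ in terms of classes $b_{h,j}$ with $0\leq\chi(h)\leq\chi(g)-\delta$, where $\delta>0$ does not depend on $g$. By induction all $b_{g,i}$ vanish. The small spheres around the points $hp_j$ in their ascending discs show in the same way, by downward induction from $d$, that all $a_{g,i}$ vanish. So $P$ is perfect.

The last argument gives an integral combination of small spheres which misses $Z^+$ and has intersection number 1 with $W^s(q_i)$ and 0 with the other essential descending discs. Each of these spheres is null-homologous in $\tM$. Remove cancelling intersections by tubes along arcs in the discs, and join the components by tubes in $X$. This gives (2).
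\end{proof}

Let $N=f^{-1}(t)$ be a regular level with $d<t<\Gamma$. The \emph{descending sheets} are the surfaces $N\cap W^s(gq_i)$ with $f(gq_i)\leq t+\Gamma$. The \emph{ascending sheets} are the surfaces $N\cap W^u(hp_j)$ with $f(hp_j)\geq t-\Gamma$. They form a locally finite family, and every short trajectory through $N$ is an intersection point of two sheets. A sheet is essential if its disc is. Put $\rho=\Gamma+1$.

Given immersed discs in $N$, a \emph{collision} is a segment of height at most $\rho$ which joins a point $x$ of the discs to a translate $gx'$ of another point $x'$ of the discs. For $g=1$ we mean a double point.

\begin{prop}\label{discs}
After widening the gap there are a level $N$ as above and disjoint 4-balls $F_1,\dots,F_s\subset N$. Each $F_l$ supports a finger move of an essential descending sheet through an essential ascending sheet and meets no other sheet. After these moves there are framed immersed Whitney discs in $N$ with disjoint boundaries: a disc of the first kind for each chosen pair of short trajectories, and a disc of the second kind in each $F_l$ for the two new intersection points. If $Y$ is the union of the balls and the discs, then:
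\begin{enumerate}
\item The interiors of the discs of the first kind miss the essential sheets. The interiors of the discs of the second kind miss all sheets.
\item $Y$ misses $\Theta$, the translates of the $\sigma_i$, and the thin discs of all critical points $z$ with $|f(z)-t|\leq4\rho$.
\item The balls $F_l$ and the Whitney circles are $4\rho$-separated from $gY$ for all $g\neq1$.
\item There are finitely many collisions up to translation, and they are transverse. The trajectory containing a collision tends to no critical point and meets the translates of the discs in no third point.
\end{enumerate}
\end{prop}

\begin{proof}
The trajectories in $W^s(q_i)$ form a 2-sphere, and so do those in $W^u(p_j)$. Identify each of these spheres with its translates. On them, join the two members of each chosen pair by arcs. We take the arcs pairwise disjoint, with interiors avoiding the countably many trajectories that connect two critical points. The two arcs of a pair form a circle of trajectories, none of which lies in a thin disc. By Lemma \ref{level} we can regard it as a Whitney circle in a level. No trajectory meets two different translates of these circles.

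Attach to each Whitney circle a narrow annulus in its level which pushes it into $X$. Consider the outer boundaries of these annuli, together with loops generating the groups $\pi_1S_i$. By Lemma \ref{compl}(1), each of these finitely many loops bounds a singular disc with holes in $X$, where each hole is bounded by a commutator $[a,b]$.

Let $C$ be the compact 2-complex formed by the annuli, the $S_i$, the discs with holes and all meridian discs involved. We include in $C$ an arc in $W^s(q_i)$ from each Whitney circle on this disc to the center of the meridian disc of $S_i$. By general position $C$ misses the thin discs and the lifts of the closed orbits. Use Lemma \ref{level} again to flow $C$ into a level $N=f^{-1}(t)$. As $N$ contains the Whitney circles, $d<t<\Gamma$. The flow preserves $X$ and takes meridians to meridians. From now on $\Gamma$ is fixed.

The two base paths of each commutator form an arc from an essential descending sheet to an essential ascending sheet. We put $C$ in general position in the 4-manifold $N$. Then these arcs are disjointly embedded and miss the other sheets, and $C$ misses the sets listed in (2). Moreover, no trajectory meets both a nontrivial translate of $C$ and one of these arcs or a Whitney circle, because $1+2<4$. Let the $F_l$ be thin neighborhoods of the arcs, and make a finger move in each. It creates two intersection points with an embedded framed Whitney disc in $F_l$. Afterwards the corresponding commutator is null-homotopic in $F_l$ minus the two sheets, see Casson \cite{Ca}. So each of our loops bounds a singular disc which misses the essential sheets and lies close to $C\cup\bigcup F_l$.

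This gives immersed Whitney discs of the first kind. It also lets us compress $S_i$ to a disc, using two oppositely oriented copies of each null-homotopy. Adding the meridian disc gives an immersed sphere which meets $W^s(q_i)$ once and misses the other essential sheets. It is null-homologous in $\tM$ and $N$ has trivial normal bundle, so its normal Euler number is even.

We now correct the framings as in \cite[Ch.~1]{FQ}. A boundary twist changes the framing of a disc of the first kind by $\pm1$ and creates one intersection with $W^s(q_i)$. We remove this intersection by tubing into the sphere just constructed, which changes the framing by an even number. Interior twists then correct the even part.

If the $F_l$ are thin enough and the discs stay close enough to $C\cup\bigcup F_l$, then (1)--(3) hold. For (4), note that the discs miss the closed orbits. So the two ends of a collision come from different points of the discs, and these can be perturbed independently. By (3) they are interior points. For generic discs the collisions are thus transverse and isolated, and the coincidences excluded in (4) do not occur, as they have positive codimension. By (2) no sequence of collisions converges to a broken segment, so their number is finite.
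\end{proof}

\section{Cancellation of critical points}\label{s5}

We keep the setting of Section \ref{s4}. The next lemma is the only place where the spare critical point is used.

\begin{lem}\label{embed}
After lowering $p_0$, the discs of Proposition \ref{discs} can be replaced by disjoint embedded framed Whitney discs in the new level $f^{-1}(t)$, with the same boundaries and still satisfying Proposition \ref{discs}(1). The new set $Y$ is $\rho$-separated from $gY$ for all $g\neq1$. It misses the translates of the $\sigma_i$ and the thin discs of all critical points $z$ with $|f(z)-t|\leq\rho$.
\end{lem}

\begin{proof}
Consider all segments of height at most $4\rho$ which meet $Y$ or tend to one of $p_1,\dots,p_r,q_1,\dots,q_r$. The closure of their union has a compact image $K\subset M$, and $K$ misses $\gamma$. By Proposition \ref{tube}(3), if $\chi(h)$ is large enough, then $f>t+4\rho$ on $hB$ and the part of $h\T$ between the levels $t\pm2\rho$ projects into $M\setminus K$.

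Take one collision from each translation class, and assign two such elements $h$ to each. Choose them so that the values of $\chi$ on any two differ by more than $3\rho$. Then fix $L$ with $f(hp_0)-L<t-2\rho$ for all chosen $h$.

Consider a collision from $x$ to $gx'$, with assigned elements $h_1,h_2$. In the connected manifold $N$, join $x$ by two arcs to the cross-sections of $h_1\T$ and $h_2\T$. Let $R$ be a small 4-ball neighborhood of the two arcs and the two cross-sections. Write $R^+$ for the union of the segments through $R$ between the levels $t\pm2\rho$. We can arrange the following.
\begin{itemize}
\item[(a)] These segments cross all levels between $t-2\rho$ and $t+2\rho$. No segment of height at most $2\rho$ joins $R$ to a translate of a point $p_i$ or $q_i$ with $i\geq1$.
\item[(b)] $R^+$ meets the translates of the Whitney discs only in two small discs around $x$ and $gx'$. Flowed into $R$, these are two standard discs crossing once. Also $R^+$ misses $hF_l$ for all $l$ and all $h\neq1$.
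\item[(c)] $R^+$ meets no disc $W^s(hp_0)$ with $f(hp_0)\leq t+2\rho+L$, except for $h=h_1,h_2$.
\item[(d)] The balls $R$ of all the collisions, and their translates, are pairwise $3\rho$-separated.
\end{itemize}
Indeed, these conditions hold at $x$ by Proposition \ref{discs}, and on the cross-sections by the choice of $h_1$ and $h_2$. For the arcs they follow from general position, since the sets to be avoided are of dimension at most 2 in $N$, apart from translates of the $F_l$ and of the cross-sections. Those balls are separated from one another, so an arc can be led round each of them near its boundary. The conditions then pass to small neighborhoods.

Now lower $p_0$ by $L$, keeping $t$ regular. By Lemma \ref{move} the change is supported close to $\Theta$. So we may assume that $f$ is unchanged near $Y$, near the other critical points, and on the segments of $R^+$ through $\partial R$. The vector field $v$ is unchanged.

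Let $R'$ be the set of trajectories obtained from those through $R$ by discarding the ones in $W^s(h_1p_0)\cup W^s(h_2p_0)$ and adding the ones in $W^u(h_1p_0)\cup W^u(h_2p_0)$. The points $h_1p_0$ and $h_2p_0$ now lie below $t-2\rho$. By (a) and (c), $R'$ meets each new level within $\rho$ of $t$ in a copy of the ball $R$ surgered along two circles, and the flow identifies these copies. Circles in a 4-ball are trivial. So the surgered ball is the connected sum of $R$ with two $S^2$-bundles over $S^2$, and whether or not they are twisted it has a summand $S^2\times S^2$.

The two discs in (b) are bounded by a Hopf link in $\partial R$. This link bounds two \emph{disjoint} embedded discs in $R\,\#\,(S^2\times S^2)$ which induce the same framings, namely the cocores of the two 2-handles of the punctured $S^2\times S^2$. This is Norman's trick \cite{Nor}. Place the first of them in the level $t$, and use it to replace the small disc around $x$. Place the second in the level $t+\chi(g)$, translate it by $g^{-1}$, and use it to replace the small disc around $x'$. Do this for every chosen collision.

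We check that no collision remains or is created. The two replacement discs of one collision lie on disjoint sets of trajectories of $R'$. A trajectory of $R'$ which passes through $R$ is controlled by (a), (b) and (d). Any other trajectory of $R'$ lies in $W^u(h_1p_0)\cup W^u(h_2p_0)$, where the old function exceeds $t+4\rho$. It therefore meets no translate of the old set $Y$ or of a ball $R$ lying within $3\rho$ of $t$, and it lies in no sheet. It could belong to a translate of one of the sets $R'$ by some $h$ with $|\chi(h)|\leq3\rho$ only if $h$ took one chosen element to another. Our choice then forces $h=1$ and the same collision.

So the new discs are disjointly embedded, the replacement discs miss all sheets, and $Y$ is $\rho$-separated from its other translates. A small perturbation of the replacement discs moves them off the thin discs.
\end{proof}

\begin{theo}\label{cancel}
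Let $\alpha$ be a $CC^1$ class on a closed connected smooth 5-manifold, and let $\omega\in\alpha$ be reduced, with a transverse gradient. Let $p_0,p_1,\dots,p_r$ be critical points of index $2$ and $q_1,\dots,q_r$ critical points of index $3$, all in distinct $G$-orbits. Suppose that
\[
\big([q_i:p_j]\big)_{1\leq i,j\leq r}=I-A\qquad\text{with }\|A\|<1 .
\]
Then $\alpha$ contains a reduced form with $r$ fewer critical points of each index.
\end{theo}

\begin{proof}
Use Lemma \ref{move} to bring $p_1,\dots,p_r$ to a common value, which we call $0$, and $q_1,\dots,q_r$ to a common value $\Gamma>0$. Then lower the other points of index 2 and raise the other points of index 3 by $\Gamma+1$. Now $p_1,\dots,p_r,q_1,\dots,q_r$ are prepared. Apply Proposition \ref{tube} to $p_0$. By Lemma \ref{indep} the points remain prepared, so Proposition \ref{discs} and Lemma \ref{embed} apply.

Let $U$ be a small compact neighborhood of $Y$ in the level $f^{-1}(t)$. It is $\rho$-separated from its other translates, and it misses the trajectories and thin discs named in Lemma \ref{embed}. Let $\phi$ be the result of the ambient isotopy, supported in $U$, which first makes the finger moves and then makes the Whitney moves across all the discs. It acts on the descending sheets, while the ascending sheets stay fixed. Let $v'$ be a gradient with holonomy $\phi$ across $U$ and its translates.

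We claim that the only short trajectories of $v'$ are the translates of the $\sigma_i$. A short trajectory which misses all translates of $U$ is a trajectory of $v$. It is then a translate of some $\sigma_i$, since every other short trajectory of $v$ has a translate on a Whitney circle.

By separation, a short trajectory of $v'$ meets at most one translate of $U$, and we may assume that this is $U$ itself. It then gives a point of
\[
\phi\big(W^s(gq_i)\cap U\big)\cap W^u(hp_j)\qquad\text{with }\chi(h)\geq\chi(g),
\]
where the discs are those of $v$. Let us see that there is no such point.

The Whitney moves remove the intersections created by the finger moves and those in the chosen pairs. A move of the second kind creates no new intersection of sheets. Consider a move of the first kind. The two sheets on its boundary have $\chi(g)=0$ and $0\leq\chi(h)\leq d$. The sheets crossing its interior are not essential, so they have $\chi(g)>d$ or $\chi(h)<0$. Every intersection left near this disc involves one of the latter sheets, and in each case $\chi(h)<\chi(g)$. This proves the claim.

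Since $U$ misses the relevant thin discs, every trajectory of $v'$ of height at most $\rho$ between two critical points still runs from index 3 to index 2. So there are no broken trajectories of such height between critical points. We can therefore perturb $v'$ to a transverse gradient for which the claim remains true.

Finally lower all points of index 2, other than $p_1,\dots,p_r$, by $\Gamma+1$. Then there is an $\varepsilon>0$ such that each trajectory from $q_i$ to a critical point, other than $\sigma_i$, ends below $-\varepsilon$. The compact sets $\big(W^s(q_i)\cap\{f\geq0\}\big)\cup\{p_i\}$ and their translates are pairwise disjoint. By \cite[Lm.~3.3]{Sch}, a local form of Milnor's first cancellation theorem, $p_i$ and $q_i$ can be cancelled in an arbitrarily small neighborhood of this set. Do this equivariantly for all $i$.
\end{proof}

\section{The simple homotopy type of the Novikov complex}\label{s6}

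It remains to create the block $I-A$. This part needs no Whitney trick. Let $\mathcal E$ denote the group generated by the elementary matrices over $\Lambda$ and the diagonal matrices with entries $\pm g$. We write products as compositions of maps.

\begin{lem}\label{alg}
Let $C_*$ and $D_*$ be simple homotopy equivalent based complexes in degrees $3$ and $2$, with square boundary matrices $\partial_C$ and $\partial_D$. Then there are identity matrices $I,I'$ and $P,Q\in\mathcal E$ such that
\[
P(\partial_C\oplus I)Q=\Delta_1(\partial_D\oplus I')\Delta_2,
\]
where $\Delta_1$ and $\Delta_2$ are diagonal with entries of the form $1-a$, $\|a\|<1$.
\end{lem}

\begin{proof}
Let $\varphi:D_*\to C_*$ be a simple equivalence. Its mapping cone is a short exact sequence $0\to D_3\to C_3\oplus D_2\to C_2\to0$. Choose a splitting $(s_1,s_2):C_2\to C_3\oplus D_2$, so that $\partial_Cs_1-\varphi_2s_2=1$. Define $U:D_3\oplus C_2\to C_3\oplus D_2$ and $V:D_2\oplus C_2\to C_2\oplus D_2$ by
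\[
U(x,z)=(\varphi_3x+s_1z,\ \partial_Dx+s_2z),\qquad
V(y,z)=(z+\varphi_2(y+s_2z),\ y+s_2z).
\]
Then $(\partial_C\oplus1)U=V(\partial_D\oplus1)$. The map $U$ is an isomorphism with torsion $\pm\tau(\varphi)=0$, and $V$ is a product of two elementary block matrices and a permutation. After adding further identity blocks, $U$ and $V$ are thus products of matrices in $\mathcal E$ and diagonal matrices with entries $1-a$. The latter normalize $\mathcal E$, so they can be moved to the right of each product.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
Let $D_*$ be the given complex, and let $C_*$ be the Novikov complex of a reduced form in $\alpha$. Its boundary matrix is square because $M$ has Euler characteristic zero. Apply Lemma \ref{alg}.

We show that $P(\partial_C\oplus I)Q$ can be approximated arbitrarily well by the boundary matrix of a reduced form. We use two moves from \cite{Sch}, both of which are valid in dimension five.
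\begin{itemize}
\item A pair of critical points of index 2 and 3 can be inserted in a small neighborhood of a generic point \cite[Prop.~5.4]{Sch}. The height of a trajectory segment returning to this neighborhood tends to infinity as the neighborhood shrinks. So the new matrix is as close to the old matrix $\oplus\,(1)$ as we like.
\item After adjusting two critical values by Lemma \ref{move}, an elementary change of basis with entry $\pm g$ can be approximated arbitrarily well \cite[Prop.~5.2]{Sch}.
\end{itemize}
Diagonal matrices with entries $\pm g$ are realized by changing lifts and orientations. Since $\Z G$ is dense in $\Lambda$, these moves approximate the action of every element of $\mathcal E$.

We obtain a reduced form with $k+r$ critical points of each index, where $r$ is the size of $I'$. The last $r\times r$ block of its boundary matrix has the form $I-A$ with $\|A\|<1$. As $k\geq1$, there is a further critical point of index 2. Now apply Theorem \ref{cancel}.
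\end{proof}

\begin{lem}\label{fold}
If $\alpha$ is $CC^1$, then $\mu(\alpha)$ is attained by a complex $\Lambda^k\to\Lambda^k$ in degrees $3$ and $2$.
\end{lem}

\begin{proof}
Let $D_*$ attain $\mu(\alpha)$. It is chain equivalent to the Novikov complex of a reduced form. So if its lowest nonzero degree is $j\leq1$, the boundary $\partial:D_{j+1}\to D_j$ has a section $s$. Add the complex $1:D_j\to D_j$ in degrees $j+2$ and $j+1$. The elementary automorphisms $(x,y)\mapsto(x+sy,y)$ and $(x,y)\mapsto(x,y-\partial x)$ of $D_{j+1}\oplus D_j$ then split off the complex $1:D_j\to D_j$ in degrees $j+1$ and $j$. This moves $D_j$ to degree $j+2$ and changes neither the total rank nor the simple homotopy type.

Dually, a highest nonzero degree $j\geq4$ can be moved to $j-2$. Repeating these steps leaves only degrees 2 and 3. The two ranks agree because the Euler characteristic is zero.
\end{proof}

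\begin{proof}[Proof of Theorem \ref{main}]
If $\mu(\alpha)>0$, then Lemma \ref{fold} and Theorem \ref{real} give $m(\alpha)\leq\mu(\alpha)$, and hence equality. If $\mu(\alpha)=0$, apply Theorem \ref{real} to the complex $1:\Lambda\to\Lambda$. This gives $m(\alpha)\leq2$, and $m(\alpha)$ is even because the Euler characteristic is zero. The value 0 occurs for $S^1\times S^4$, and the value 2 in Example \ref{e8}.
\end{proof}

\section{Infinite cyclic groups and aspherical manifolds}\label{s7}

\begin{proof}[Proof of Corollary \ref{farber}]
The kernel of $\chi$ is trivial, so $\alpha$ is $CC^1$, see \cite[\S2]{Sch}. The ring $\Lambda$ of integral Laurent series is Euclidean, and its units are the series $\pm g(1-a)$ with $\|a\|<1$. Put the boundary matrix of a reduced form into Smith normal form by elementary operations, and discard the units. What remains is a square matrix whose size is the least number $b_2+q_2$ of generators of its cokernel $H_2(M;\Lambda)$. By Lemma \ref{fold} no smaller complex is possible. So $\mu(\alpha)=2(b_2+q_2)$, and Theorem \ref{main} applies.
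\end{proof}

The following example is of the kind considered in \cite{Ke,We}.

\begin{exam}\label{e8}
Let $X_0$ be Freedman's closed simply connected topological 4-manifold with intersection form $E_8\oplus E_8$. Its Kirby--Siebenmann invariant vanishes \cite{FQ}, so $M=X_0\times S^1$ has a smooth structure \cite{KS}. Let $\alpha$ generate $H^1(M;\Z)$. Then $H_*(M;\Lambda)=0$, so $\mu(\alpha)=0$ by the preceding proof. A nonsingular form in $\alpha$ would define a smooth fibration over $S^1$ with fiber homotopy equivalent to $X_0$. This contradicts Donaldson's theorem \cite{Do}. Hence $m(\alpha)=2$.
\end{exam}

\begin{proof}[Proof of Corollary \ref{asph}]
The corresponding class $\alpha$ is $CC^1$. On an aspherical 5-manifold this implies that $C_*(M;\Lambda)$ is acyclic \cite[Prop.~9.8]{Sch}. For an integral class the torsion of this complex is the image of the Farrell--Siebenmann fibering obstruction in $\Wh(G)$, see Ranicki \cite{Ra} and \cite[\S6]{Sch}. So it vanishes, and $\mu(\alpha)=0$. Theorem \ref{main} gives a Morse form in $\alpha$ with at most two critical points. Its periods are integers, so it is the differential of a map to $\R/\Z$.
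\end{proof}

\end{document}
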